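\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{remark}{Remark}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\newcommand{\ER}{Erd\H{o}s-R\'enyi }

\begin{document}

\title{Two phase transitions for the longest path\\ in a supercritical \ER graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the asymptotic density of the longest simple path in an \ER graph with $N$ vertices and connection probability $c/N$ is not an analytic function of $c>1$. It has finitely many singular points, one of which lies in $(1,e)$ and another in $(e,4)$. The longest path therefore undergoes at least two phase transitions after the birth of the giant component. The proof expresses the density through an invariant curve of an explicit map of the plane.
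\end{abstract}

\section{Introduction}

When its average degree $c$ exceeds $1$, an \ER graph with $N$ vertices has a giant component. Its density $\rho_c$ is the positive root of $1-\rho_c=e^{-c\rho_c}$, an analytic function of $c>1$. Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that the graph then also contains a simple path of linear length, and Krivelevich and Sudakov \cite{KrS} obtained such a path by Depth First Search. Enriquez, Faraud and M\'enard \cite{EFM} computed the length $(\rho_c-\mathrm{Li}_2(\rho_c)/c)N$ reached by this algorithm, and asked how it compares with the optimum.

The optimum has mostly been studied at the two ends of the supercritical range, where it is larger. For $c=1+\varepsilon$ with $\varepsilon$ small, it lies between $1.581\,\varepsilon^2N$ (Anastos \cite{An2}) and $1.739\,\varepsilon^2N$ (Kemkes and Wormald \cite{KW}). For large $c$, Anastos and Frieze \cite{AF} proved that its density converges. Anastos \cite{An1} extended this to $c\ge20$, where the fluctuations of the longest cycle are Gaussian \cite{AEKP}. The recent preprint \cite{X} is devoted to Erd\H{o}s's conjecture on longest cycles; we do not use it, and we claim no priority for the mere existence of the limit. On the physics side, Marinari, Monasson and Semerjian \cite{MMS,MS} studied long cycles by the non-rigorous cavity method.

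\bigskip

One might expect a single analytic function to join the two ends, as happens for the giant component and for its $2$-core. We prove that this is false.

\begin{theorem}\label{th:transitions}
Let $H_N$ be the length of the longest simple path in an \ER graph with $N$ vertices and parameter $c/N$. For every $c>1$, the ratio $H_N/N$ converges in probability to a constant $f(c)$. The function $f$ is continuous, and the set $\Sigma$ of points of $(1,\infty)$ at which it is not real analytic is finite. Moreover
\[
\Sigma\cap(1,e)\neq\emptyset\qquad\text{and}\qquad\Sigma\cap(e,4)\neq\emptyset .
\]
The same holds for the longest cycle, with the same function $f$.
\end{theorem}

The closest known phenomenon is the singularity of the matching number at $c=e$, found by Karp and Sipser \cite{KaS}. In Theorem \ref{th:transitions}, the number $e$ is only a convenient value lying between two transitions. A rough numerical evaluation of the formula of Theorem \ref{th:formula} suggests that $\Sigma$ has exactly two points, near $2.67$ and $2.88$. We do not prove this, nor do we determine the order of the transitions.

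\section{An invariant curve and the limiting length}

We write $\mathcal G_N$ for the random graph, with $c>1$, and set
\[
h(x)=(1+x)e^{-x},\qquad M(x)=cxe^{-x}=-ch'(x),\qquad c_*=c(1-\rho_c)=ce^{-c\rho_c}.
\]
Recall that $c_*<1$ and $c_*e^{-c_*}=ce^{-c}$.

\subsection{The invariant curve}

Consider the map of the plane
\[
\Theta(s,b)=\bigl(a,\;ch(a)-ce^{-b}\bigr),\qquad\text{where } a=se^b/c .
\]
It fixes $(0,c\rho_c)$, where its differential is diagonal with entries $1/c_*$ and $c_*$. We use the unstable manifold theorem in the following form \cite{CFL,PM}. Near a saddle point, the points having a backward orbit that stays near the saddle form a curve tangent to the expanding direction. For an analytic family of maps this curve is analytic, jointly with the parameter. Compact arcs of its forward images depend continuously on the map in the $C^3$ topology.

Here the curve is the graph of a function $g=g_c$ with $g(0)=c\rho_c$ and $g'(0)=0$. Its invariance reads
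\begin{equation}\label{eq:g}
g(T(s))=ch(T(s))-ce^{-g(s)},\qquad\text{where } T(s)=se^{g(s)}/c .
\end{equation}

\begin{proposition}\label{prop:curve}
There are numbers $0<s_c<a_c$, with $s_c<1$, such that $g$ continues analytically to $[0,a_c]$ and the following hold.
\begin{enumerate}
\item[(i)] We have $g'<0$ on $(0,a_c]$, $g(s_c)=a_c$ and $g(a_c)=s_c$. The map $T$ is an increasing diffeomorphism from $[0,s_c]$ onto $[0,a_c]$. On $(0,s_c]$, equation \eqref{eq:g} holds and $s<T(s)\le g(s)$.
\item[(ii)] If $s\in[0,a_c]$ satisfies $s\le T(s)\le g(s)$, then $s\le s_c$.
\item[(iii)] The numbers $s_c$ and $a_c$ are analytic in $c$, and $g_c(x)$ is analytic in $(c,x)$ on a neighborhood of $\{c>1,\ 0\le x\le a_c\}$.
\end{enumerate}
\end{proposition}

Thus $g$ is a decreasing bijection of the interval $I_c=[s_c,a_c]$. We call $z_c$ its fixed point, which is also analytic in $c$.

\subsection{The limiting length and its three regimes}

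For $x\in I_c$, put
\[
F_c(x)=\frac1{2c}\left(\int_0^xg+\int_0^{g(x)}g-xg(x)\right).
\]

\begin{theorem}\label{th:formula}
For every $c>1$, the lengths of the longest path and of the longest cycle of $\mathcal G_N$, divided by $N$, converge in probability to
\[
f(c)=\min_{x\in I_c}F_c(x).
\]
\end{theorem}

Until this is proved, $f$ denotes the minimum above. It is continuous by Proposition \ref{prop:curve}. Writing $k=g\circ g$, we have
\begin{equation}\label{eq:Fprime}
F_c'(x)=\frac{g'(x)}{2c}\,\bigl(k(x)-x\bigr).
\end{equation}
Since $k$ fixes both endpoints of $I_c$, every minimizer is a fixed point of $k$. Two candidates for the minimum exist for all $c>1$, and both are analytic in $c$:
\[
f_0(c)=F_c(z_c),\qquad f_1(c)=F_c(s_c)=F_c(a_c).
\]

\begin{theorem}\label{th:regimes}
\begin{enumerate}
\item[(i)] For $c$ close enough to $1$, we have $f(c)=f_0(c)$.
\item[(ii)] We have $f(e)<f_0(e)$ and $f(e)<f_1(e)$.
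\item[(iii)] For $c$ in a neighborhood of $4$, and for all large $c$, we have $f(c)=f_1(c)$.
\end{enumerate}
\end{theorem}

\section{Cavity messages and strategy of the proof}

\subsection{Messages and profiles}\label{sec:messages}

The graph $\mathcal G_N$ converges locally, in probability, to the Galton-Watson tree $\T$ with Poisson($c$) offspring and root $o$. Locally, a long path is a subgraph whose degrees are $0$ or $2$. Let $X_{u\to v}$ stand for the number of edges that an optimal such subgraph gains on the side of $u$ by using the edge $uv$, this edge included. Let $X_{(1)}\ge X_{(2)}$ be the two largest messages that $u$ receives from its other neighbors, a missing message being $-\infty$. Using $uv$ is worth $1+X_{(1)}$, and not using it is worth $(X_{(1)}+X_{(2)})_+$. This motivates the recursion
\begin{equation}\label{eq:rec}
X_{u\to v}=1+\min\bigl(X_{(1)},-X_{(2)}\bigr).
\end{equation}

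Feed \eqref{eq:rec} with a Poisson($c$) number of independent copies of a variable $X\in[-\infty,\infty)$, and put $w(t)=c\,\P(X>t)$. The number of inputs above $t$ is Poisson with mean $w(t)$. Hence the output has the law of $X$ if and only if, for almost every $t>0$,
\begin{equation}\label{eq:w}
w(1+t)=c\,w(t)e^{-w(-t)},\qquad w(1-t)=ch(w(t))-ce^{-w(-t)}.
\end{equation}
We call \emph{profile} a non-increasing solution of \eqref{eq:w} with $w(-\infty)=c\rho_c$ and $w(+\infty)=0$. Its \emph{value} is
\begin{equation}\label{eq:B}
B(w)=\int_0^\infty K\bigl(w(t),w(-t)\bigr)dt-\frac1{2c}\int_0^1w(t)w(1-t)\,dt,
\qquad K(a,b)=\int_0^a\bigl(h(x)-h(b)\bigr)dx .
\end{equation}
Note that $K(a,b)\ge K(a,a)>0$ when $0<a\le b$. If $X_+$ is integrable and $X'$ is an independent copy of $X$, then
\begin{equation}\label{eq:bethe}
B(w)=\E\bigl(X_{(1)}+X_{(2)}\bigr)_+-\frac c2\,\E(X+X'-1)_+ .
\end{equation}
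Indeed,
\[
\bigl(X_{(1)}+X_{(2)}\bigr)_+=\int_0^\infty\bigl(\mathbf 1_{\{X_{(1)}>t,\ X_{(2)}>-t\}}+\mathbf 1_{\{X_{(2)}>t\}}\bigr)dt,
\]
and with $a=w(t)$, $b=w(-t)$ the integrand has mean $\int_0^ah-ae^{-b}$. The last term of \eqref{eq:bethe} is
\[
\frac1{2c}\int_\R w(t)w(1-t)\,dt=\frac1{2c}\int_0^1w(t)w(1-t)\,dt+\frac1c\int_0^\infty w(1+t)w(-t)\,dt,
\]
and $w(1+t)w(-t)/c=abe^{-b}$ by \eqref{eq:w}.

We rely on a standard construction of the objective method \cite{Al,AS}. Given a law fixed by the recursion, one places independent messages with this law at depth $R$, propagates them, and lets $R\to\infty$. This marks every oriented edge of $\T$ so that the recursion holds everywhere. Given the degree of $o$, the messages entering $o$ are independent with the given law. The two messages on a typical edge are independent. The marked tree is unimodular, that is, it satisfies the mass transport principle \cite{AL}. All this remains true if the constant $1$ in \eqref{eq:rec} is replaced by i.i.d.\ edge weights $W_{uv}$. The independent variables on an edge are then $W_{uv}$, $X_{u\to v}-W_{uv}$ and $X_{v\to u}-W_{uv}$.

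\subsection{Strategy of the proof}

Equations \eqref{eq:w} say that a profile is made of backward orbits of $\Theta$ converging to the saddle. In Section \ref{sec:curve} we show that the unstable curve does not fold in the region that these orbits can visit. It follows, in Section \ref{sec:profiles}, that $f(c)$ is the least value of a profile.

Section \ref{sec:upper} turns a minimizing profile into an upper bound for $H_N$. For the lower bound, in Section \ref{sec:lower}, we break ties with a small noise and allow paths to end at a price, a device borrowed from W\"astlund \cite{W}. The resulting subgraph of $\T$ is transferred to $\mathcal G_N$ by rounding a linear program. Its pieces are joined by sprinkling and Depth First Search, in the spirit of \cite{AKS,KrS}. The formula obtained has the same shape as those of Bordenave, Lelarge and Salez \cite{BLS} and Salez \cite{Sa} for matchings and $b$-matchings. Their recursions are mon\-o\-tone, which \eqref{eq:rec} is not.

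Section \ref{sec:regimes} locates the minimizer. We use the Schwarzian derivative, as in one-dimensional dynamics \cite{Si}. On $I_c$, that of $g$ is positive for $c$ near $1$ and negative for large $c$.

\begin{remark}
The profile built below from the point $z_c$ describes messages whose finite values lie in $\Z$. For the endpoints of $I_c$ they lie in $\Z+1/2$, and for any other fixed point of $k$ both kinds of values occur. Theorem \ref{th:regimes} thus exhibits an integer regime, a mixed regime and a half-integer regime.
\end{remark}

\section{The proofs}

\subsection{Construction of the curve}\label{sec:curve}

Put $r=ch-g$ and $p=-g'=M+r'$. Equation \eqref{eq:g} and its derivative give, for $a=T(s)$,
\begin{equation}\label{eq:r}
r(a)=ce^{-g(s)}=\frac sa,\qquad T'(s)=\frac{1-sp(s)}{r(a)},\qquad r'(a)=\frac{r(a)^2\,p(s)}{1-sp(s)} .
\end{equation}
The curve could fold where $sp(s)=1$. The next inequality rules this out for all $c$ at once.

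\begin{lemma}\label{lem:nofold}
Let $0<s<a\le b$ with $s=cae^{-b}$. Suppose that $r$ is convex and non-decreasing on $[s,a]$, with $r(s)=ch(s)-b$ and $r(a)\le ce^{-b}$. Then $s<1$ and $s\,(M(s)+r'(s))<1$.
\end{lemma}

\begin{proof}
Let $\varrho=ce^{-b}=s/a<1$ and $m=M(b)=\varrho b$, so that $s\le m<b$. Let $\mu$ be the mean of $M$ over $[m,b]$. Since $ch(b)=\varrho+m$,
\[
0\le r(a)-r(s)\le\varrho+b-ch(s)\le\varrho+b-ch(m)=(b-m)(1-\mu).
\]
Hence $\mu\le1$. As $s/(a-s)=m/(b-m)$, convexity also gives $s\,r'(s)\le m(1-\mu)$.

The function $M$ is strictly log-concave, so
\[
\gamma:=\sqrt{mM(m)}=\sqrt{M(b)M(m)}<\mu\le1 .
\]
If we had $m\ge1$, then $M(m)>M(b)=m$ and $\gamma>1$. So $s\le m<1$, and $sM(s)\le mM(m)=\gamma^2$. Altogether,
$s\,(M(s)+r'(s))\le\gamma^2+m(1-\gamma)<\gamma^2+1-\gamma\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
Call $\sigma\in(0,1)$ \emph{admissible} if $g$ is analytic on $[0,T(\sigma)]$ and if, on $(0,\sigma]$, equation \eqref{eq:g} holds, $s<T(s)<g(s)$, $sp(s)<1$, and $p$ is positive and increasing. By \eqref{eq:r}, we have $p'(0)=c+c_*^3p'(0)$, so $p'(0)>0$ and small numbers are admissible. If $\sigma$ is admissible, \eqref{eq:r} shows that $r'$ is positive and increasing on $(0,T(\sigma)]$. Therefore $p$ is positive on this interval, and increasing on its intersection with $(0,1]$.

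Let $s_c$ be the supremum of the admissible numbers, and $a_c$ the limit of $T$ at $s_c$. Suppose that $a_c=s_c$. As $s\uparrow s_c$, we have $r(T(s))\to1$, while $p(s)$ and $p(T(s))$ have the same limit $p_0\le1/s_c$. The last identity of \eqref{eq:r} then gives $p_0\ge M(s_c)+p_0$, which is absurd.

So $a_c>s_c$, and $g$ is analytic near $s_c$. Lemma \ref{lem:nofold}, applied to $(s_c,a_c,g(s_c))$, gives $s_c<1$ and $s_cp(s_c)<1$. Thus $T$ is locally invertible at $s_c$, and \eqref{eq:g} continues $g$ beyond $a_c$. If $T(s_c)<g(s_c)$, numbers slightly larger than $s_c$ would be admissible. Hence $g(s_c)=a_c$. This means that $s_c=M(a_c)$, and \eqref{eq:g} gives $g(a_c)=M(a_c)=s_c$. This proves (i).

For (ii), suppose that $s\in(s_c,a_c]$ and $s\le a\le b$, where $a=T(s)$ and $b=g(s)$. Then $b<a_c$, so $r(a)\le r(a_c)=ce^{-a_c}<ce^{-b}$. If $a=s$, then $ce^{-b}=1$ and $r(a)=ch(s)-b\ge ch(b)-b=1$, a contradiction. If $a>s$, Lemma \ref{lem:nofold} gives $s<1$ and $sp(s)<1$. As $p$ increases on $[0,s]$, so does $T$. Then $a>T(s_c)=a_c>b$, again a contradiction.

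For (iii), finitely many iterations of $T^{-1}$ send $[0,a_c]$ into any given neighborhood of $0$. Since $T'>0$, the implicit function theorem and \eqref{eq:g} propagate joint analyticity from such a neighborhood to $[0,a_c]$. Finally $s_c$ is the first zero of $T-g$, and this zero is simple.
\end{proof}

For later use, we record three facts established along the way. On $[0,a_c]$ the function $r$ is increasing and convex, with $c_*\le r<1$. We have $s_c=M(a_c)$. The inequality $T(s)\le g(s)$ is equivalent to $s\le M(g(s))$.

\subsection{The least value of a profile}\label{sec:profiles}

\begin{lemma}\label{lem:profiles}
Every profile satisfies $B(w)\ge f(c)$. Equality holds for a profile that approaches its two limits exponentially fast.
\end{lemma}

\begin{proof}
Let $w$ be a profile and $P(t)=(w(t),w(1-t))$. For almost every $t>0$, equations \eqref{eq:w} give $\Theta(P(t+j+1))=P(t+j)$ for all integers $j\ge0$. Moreover $P(t+j)$ tends to the saddle, so it lies on the graph of $g$ for large $j$.

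Suppose that $P(t+1)=(s,g(s))$ with $s\le a_c$. Monotonicity gives $w(1+t)\le w(t)\le w(-t)$, that is, $s\le T(s)\le g(s)$. By Proposition \ref{prop:curve}, $s\le s_c$ and $P(t)=(T(s),g(T(s)))$. A downward induction shows that, for almost every $t>0$,
\begin{equation}\label{eq:reflect}
w(t)=T(w(1+t))\le a_c,\qquad w(1-t)=g(w(t)).
\end{equation}
For almost every $t\in(0,1)$ this also applies to $1-t$. Hence $w(t)\in I_c$ and $k(w(t))=w(t)$.

Next, for $s\in[0,s_c]$,
\[
K(T(s),g(s))=\frac1c\int_s^{T(s)}g .
\]
Indeed, both sides vanish at $0$. With $a=T(s)$ and $b=g(s)$, both have differential $(h(a)-h(b))\,da+abe^{-b}\,db$. Summing along the orbit, we get
$\sum_{j\ge0}K(w(t+j),w(-t-j))=\frac1c\int_0^{w(t)}g$. We insert this in \eqref{eq:B} and symmetrize under $t\mapsto1-t$ to obtain
\[
B(w)=\int_0^1F_c(w(t))\,dt\ge f(c).
\]

Conversely, let $x$ minimize $F_c$. Then $k(x)=x$ and $F_c(g(x))=F_c(x)$, so we may assume $x\ge g(x)$. Set $w=x$ on $[0,1/2)$ and $w=g(x)$ on $[1/2,1)$. Extend $w$ by $w(1+t)=T^{-1}(w(t))$ for $t\ge0$, and by $w(-t)=g(w(1+t))$ for $t>0$. This function is non-increasing, because $T^{-1}(x)\le s_c\le g(x)$ and $g(T^{-1}(x))\ge a_c\ge x$. It satisfies \eqref{eq:reflect}, hence \eqref{eq:w}, and its value is $F_c(x)$. It converges exponentially fast at both ends since $T'(0)=1/c_*>1$.
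\end{proof}

\subsection{The upper bound}\label{sec:upper}

Suppose that, for some $\delta>0$ and along a subsequence, the event $\{H_N\ge(f(c)+\delta)N\}$ has probability bounded away from $0$. Conditionally on this event, $\mathcal G_N$ still converges locally to $\T$. Mark a longest path and extract a further subsequence. The limit is a unimodular subgraph $\Gamma$ of $\T$, with all degrees in $\{0,2\}$ and $\P(\deg_\Gamma o=2)\ge f(c)+\delta$.

Add messages following the minimizing profile of Lemma \ref{lem:profiles}, independently of $\Gamma$ given $\T$. A message coming from a finite subtree equals $-\infty$. These two events both have probability $1-\rho_c$, so they coincide almost surely. Call an edge \emph{active} if its two messages are finite. The edges of $\Gamma$ lie on doubly infinite paths, so they are active. If a vertex receives at least two finite messages, all the corresponding edges are active. Otherwise none of its edges is.

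For an active edge $uv$, put
\[
\Delta_{uv}=X_{u\to v}+X_{v\to u}-1,\qquad y_v(u)=X_{u\to v}-\tfrac12\Delta_{uv},
\]
so that $y_v(u)+y_u(v)=1$. A \emph{choice} at $v$ is a set $A$ of zero or two neighbors joined to $v$ by active edges. Its weight is $X(A)=\sum_{u\in A}X_{u\to v}$. Let $A^*$ be a choice of maximal weight. By \eqref{eq:rec},
\begin{equation}\label{eq:gap}
\Delta_{uv}=\max_{A\ni u}X(A)-\max_{A\not\ni u}X(A).
\end{equation}
In particular $\Delta_{uv}\ge0$ for $u\in A^*$, and $\Delta_{uv}\le0$ for the other $u$. We claim that every choice $A$ satisfies
\[
X(A^*)-X(A)\ge\frac12\sum_{u\in A\triangle A^*}|\Delta_{uv}| .
\]
If $|A\triangle A^*|=2$, then by \eqref{eq:gap} the left side is at least each of the two terms $|\Delta_{uv}|$. If $A^*=\{u_1,u_2\}$ and $A=\{u_3,u_4\}$ are disjoint, add the inequalities for $\{u_1,u_3\}$ and $\{u_2,u_4\}$. This proves the claim, which can be rewritten as
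\[
\sum_{u\in A}y_v(u)\le X(A^*)-\frac12\sum_u(\Delta_{uv})_+ .
\]

Take $v=o$, and let $A$ be the set of neighbors of $o$ in $\Gamma$. All terms are integrable, since finite messages have exponential tails. By mass transport and $y_v(u)+y_u(v)=1$, the left side has mean $\P(\deg_\Gamma o=2)$. By \eqref{eq:bethe}, the right side has mean $B(w)=f(c)$. This is a contradiction. Hence $H_N\le(f(c)+o(1))N$ with high probability.

\subsection{The lower bound}\label{sec:lower}

\begin{lemma}\label{lem:tree}
For every $\delta>0$, there is a unimodular subgraph $\Gamma$ of $\T$, of maximum degree at most $2$, such that $\P(\deg_\Gamma o=2)\ge f(c)-\delta$ and $\P(\deg_\Gamma o=1)\le\delta$.
\end{lemma}

\begin{proof}
Fix $\lambda>1$ and $\varepsilon\in(0,1)$, and modify \eqref{eq:rec} in two ways. The constant $1$ becomes a weight $W_{uv}$, uniform on $[1,1+\varepsilon]$. Every vertex also receives two extra inputs equal to $-\lambda$. The new recursion acts continuously on the laws on $[-\lambda-1,\lambda+2]$. By the Schauder--Tychonoff theorem it has a fixed point, which has no atom. Mark $\T$ accordingly, and let $\Gamma$ be the set of edges with $X_{u\to v}+X_{v\to u}>W_{uv}$.

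Almost surely, no message entering $o$ is tied with another input, and $X_{(1)}+X_{(2)}\ne0$, where $X_{(1)},X_{(2)}$ are the two largest inputs of $o$, extra ones included. By the analogue of \eqref{eq:gap}, the edges of $\Gamma$ at $o$ are those carrying one of these two inputs when their sum is positive, and there are none otherwise. So the degrees in $\Gamma$ are at most $2$, and
\[
\bigl(X_{(1)}+X_{(2)}\bigr)_+=\sum_{u:\,uo\in\Gamma}X_{u\to o}-\lambda\mathbf 1_{\{\deg_\Gamma o=1\}} .
\]
Write $\pi_j=\P(\deg_\Gamma o=j)$. By mass transport,
\begin{equation}\label{eq:primal}
\begin{split}
B_{\lambda,\varepsilon}&:=\E\bigl(X_{(1)}+X_{(2)}\bigr)_+-\frac c2\,\E(X+X'-W)_+\\
&\phantom{:}=\frac12\,\E\sum_{u:\,uo\in\Gamma}W_{uo}-\lambda\pi_1\ \le\ \pi_2+\varepsilon-(\lambda-1)\pi_1 .
\end{split}
\end{equation}

Let $\varepsilon\to0$ along a subsequence. The fixed points converge to a fixed point of the recursion with $W=1$, and $B_{\lambda,\varepsilon}\to B_\lambda\le1$. Let $w_\lambda(t)=c\,\P(X>t)$ for this limit. The computations of Section \ref{sec:messages} remain valid. They show that $w_\lambda$ satisfies \eqref{eq:w} and that $B_\lambda$ is given by \eqref{eq:B}, provided $w_\lambda(-t)$ is read as $+\infty$ for $t>\lambda$.

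We claim that $w_\lambda\ge\log c$ on $(-\infty,0)$. If $w_\lambda$ vanished on $(0,\infty)$, the second equation would give $w_\lambda(1-t)\ge c(1-e^{-w_\lambda(-t)})$ for almost every $t>0$. Positivity would then propagate from $(-\infty,-\lambda-1)$ to $(0,1)$, a contradiction. So $w_\lambda(t)>0$ for small $t>0$. For such $t$, the first equation and $w_\lambda(1+t)\le w_\lambda(t)$ give $w_\lambda(-t)\ge\log c$. The claim follows by monotonicity.

By Helly's theorem, along a sequence $\lambda\to\infty$ the functions $w_\lambda$ converge almost everywhere to a non-increasing solution $w$ of \eqref{eq:w}. The first integrand in \eqref{eq:B} is non-negative, so Fatou's lemma gives $B(w)\le\liminf B_\lambda\le1$. In particular $\int_0^\infty K(w(t),w(t))\,dt$ is finite, which forces $w(+\infty)=0$. Then $\beta=w(-\infty)$ solves $\beta=c(1-e^{-\beta})$, and $\beta\ge\log c>0$. Hence $\beta=c\rho_c$ and $w$ is a profile.

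Lemma \ref{lem:profiles} now gives $\liminf B_\lambda\ge f(c)$. It remains to take $\lambda$ large, and then $\varepsilon$ small, in \eqref{eq:primal}.
\end{proof}

\begin{lemma}\label{lem:paths}
For every $\delta>0$ and every integer $\ell\ge2$, with high probability $\mathcal G_N$ contains disjoint paths of $\ell$ vertices each, covering at least $(f(c)-\delta)N$ vertices.
\end{lemma}

\begin{proof}
For a vertex $v$, consider vectors indexed by its neighbors. Let $Q_v$ be the convex hull of $0$ and of the indicator vectors of pairs of neighbors. Fix a large constant $\kappa$. For $x=(x_v)\in\prod_vQ_v$, define the concave function
\[
\Phi(x)=\frac12\sum_v\sum_{u\sim v}x_v(u)-\kappa\sum_{uv\in E(\mathcal G_N)}|x_v(u)-x_u(v)| .
\]

\smallskip\noindent\emph{A fractional solution.}
Take $\Gamma$ from Lemma \ref{lem:tree}, with $\kappa^{-2}$ in place of $\delta$. Let $\chi_v\in Q_v$ be the indicator vector of the neighbors of $v$ in $\Gamma$ if there are two of them, and $0$ otherwise. Then $\frac12\E\sum_{u\sim o}|\chi_o(u)-\chi_u(o)|\le\kappa^{-2}$. Let $x_v\in Q_v$ be the conditional expectation of $\chi_v$ given the unmarked ball of radius $R$ around $v$.

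Root the tree at a typical edge $uv$. As $R\to\infty$, the variables $x_v(u)$ and $x_u(v)$ converge in $L^1$ to the conditional expectations of $\chi_v(u)$ and $\chi_u(v)$ given the whole unmarked tree. For large $R$, we therefore have $\frac12\E\sum_{u\sim o}|x_o(u)-x_u(o)|\le2\kappa^{-2}$. Apply the same local rule in $\mathcal G_N$, with $x_v=0$ when the ball is not a tree. By local convergence, $\max\Phi\ge(f(c)-4/\kappa)N$ with high probability.

\smallskip\noindent\emph{Rounding.}
Now let $x$ be an extreme point of the set of maximizers of $\Phi$. Let $n_v$ be the number of non-integer coordinates of $x_v$, and $d_v$ the dimension of the smallest face of $Q_v$ containing $x_v$. The polytope $Q_v$ is a pyramid with apex $0$ over $\{\xi:\ 0\le\xi(u)\le1,\ \sum_u\xi(u)=2\}$. A face of this base is obtained by fixing some coordinates at $0$ or $1$. It is either a point, or has $j\ge2$ free coordinates, at most one coordinate fixed at $1$, and dimension $j-1$. It follows that $n_v\neq1$ and $d_v\ge n_v-1$. Hence $d_v\ge n_v/2$, with equality only if $n_v\in\{0,2\}$.

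Let $E'$ be the set of edges with $x_v(u)=x_u(v)\in(0,1)$. If $\sum_vd_v>|E'|$, we can move $x$ in two opposite directions inside the faces while preserving the equalities on $E'$. Integer coordinates do not move, so $\Phi$ is locally affine along this line, hence constant. This contradicts extremality. Thus
\[
\sum_vd_v\le|E'|\le\frac12\sum_vn_v\le\sum_vd_v .
\]
All these inequalities are equalities. So $E'$ carries all the non-integer coordinates and is a union of disjoint cycles. At each vertex of such a cycle, $x_v$ lies on a segment whose ends are integer vectors differing exactly on the two edges of the cycle.

On each cycle, give up the equality on one edge. The remaining equalities leave a one-parameter family with two integer ends. Move to an end at which the first sum in $\Phi$ is not smaller. This decreases $\Phi$ by at most $\kappa$. With high probability $\mathcal G_N$ has $o(N)$ disjoint cycles, since it has few cycles of any bounded length. We thus obtain an integer point $x$ with $\Phi(x)\ge(f(c)-5/\kappa)N$.

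Keep the edges chosen by both of their ends. They form a graph of maximum degree at most $2$, with at least $\Phi(x)$ edges. Only $O(N/\kappa)$ edges are chosen by a single end, so this graph has $O(N/\kappa)$ vertices of degree $1$, and $O(N/\kappa)$ non-trivial components. Cutting it into paths of $\ell$ vertices wastes $O(\ell N/\kappa)$ vertices. Taking $\kappa$ large ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:formula}]
In view of Section \ref{sec:upper}, it remains to find a long cycle, and we may assume $f(c)>0$. Fix small $\delta,\eta>0$. The graph of parameter $c/N$ contains the union of two independent graphs of parameters $(c-\eta)/N$ and $\eta/N$. In the first one, Lemma \ref{lem:paths} provides $n\ge(f(c-\eta)-\delta)N/\ell$ paths of $\ell$ vertices, which we orient.

Let $j=\lfloor\ell^{2/3}\rfloor$. Draw an arc from one path to another if the second graph has an edge between the last $j$ vertices of the former and the first $j$ vertices of the latter. The arcs are independent, with probability $q\sim\eta j^2/N$, and $nq$ is at least of order $\ell^{1/3}$. Take $\ell$ large enough. By a union bound over at most $4^n$ pairs, with high probability there is an arc from every set of at least $\delta n$ paths to every disjoint set of at least $\delta n$ paths.

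Run Depth First Search on this digraph, restarting it whenever its stack is empty. At some time there are as many retired nodes as unvisited ones. No arc goes from the former to the latter, so the stack is then a directed path with at least $(1-2\delta)n$ nodes. An arc from its last $\lceil\delta n\rceil$ nodes to its first $\lceil\delta n\rceil$ nodes closes a directed cycle. This yields a cycle of $\mathcal G_N$ with at least $((1-4\delta)n-2)(\ell-2j)$ vertices. We let $\ell\to\infty$, then $\delta,\eta\to0$, and use the continuity of $f$.
\end{proof}

\subsection{Proof of Theorem \ref{th:regimes}}\label{sec:regimes}

The Schwarzian derivative of $g$ is
\[
Sg=(\log p)''-\tfrac12\bigl((\log p)'\bigr)^2 .
\]
It satisfies $Sk=(Sg\circ g)\,p^2+Sg$, and $\bigl((k')^{-1/2}\bigr)''=-\frac12(k')^{-1/2}Sk$.

Since $k$ fixes $s_c$, $z_c$ and $a_c$, Rolle's theorem gives a point where $k'=1$ on each side of $z_c$. If $Sg>0$ on $I_c$, then $(k')^{-1/2}$ is strictly concave. So $k'<1$ between these two points and $k'>1$ outside. It follows that $k(x)>x$ on $(s_c,z_c)$ and $k(x)<x$ on $(z_c,a_c)$. If $Sg<0$, all these signs are reversed. By \eqref{eq:Fprime},
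\begin{equation}\label{eq:schwarz}
Sg>0\text{ on }I_c\ \Longrightarrow\ f(c)=f_0(c),\qquad Sg<0\text{ on }I_c\ \Longrightarrow\ f(c)=f_1(c).
\end{equation}

\medskip\noindent\textbf{The case of $c$ close to $1$.}
Write $c=1+\varepsilon$ and $(s,b)=\varepsilon(\alpha,\beta)$. In these coordinates $\Theta$ is analytic in $(\alpha,\beta,\varepsilon)$, including at $\varepsilon=0$. It equals $\mathrm{id}+\varepsilon V+O(\varepsilon^2)$, where
\[
V(\alpha,\beta)=\Bigl(\alpha(\beta-1),\ \beta-\frac{\alpha^2+\beta^2}2\Bigr).
\]
By convergence of the Euler scheme, its $\lfloor1/\varepsilon\rfloor$-th iterate converges to the time-one map of $V$, locally uniformly with all derivatives. The rescaled fixed point tends to the saddle $(0,2)$ of $V$. A direct check shows that the ellipse $\alpha^2/3+(\beta-1)^2=1$ is invariant under the flow, and its upper arc lies in the unstable manifold of this saddle. Consequently, in $C^3([0,1.6])$,
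\[
g(\varepsilon\alpha)/\varepsilon\longrightarrow G(\alpha)=1+\sqrt{1-\alpha^2/3},
\qquad T(\varepsilon\alpha)/\varepsilon\longrightarrow\alpha .
\]
The only fixed point of $G$ is $3/2$, so $I_c/\varepsilon$ shrinks to this point. There we have $(\log|G'|)'=8/3$ and $(\log|G'|)''=80/9$, whence $SG(3/2)=16/3$. So $Sg>0$ on $I_c$ for small $\varepsilon$, and (i) follows from \eqref{eq:schwarz}.

\medskip\noindent\textbf{The case $c=e$.}
Here $M(x)=xe^{1-x}$ and $ch(x)=(1+x)e^{1-x}$. The relation $c_*e^{-c_*}=e^{1-e}$ gives $c_*>0.2245$. Also $a_c>1$, since $M(a_c)=s_c<a_c$. Below we use repeatedly \eqref{eq:r}, the inequality $p\ge M$, and the monotonicity of $r$ and $r'$.

We start with the endpoints. For $s=0.714$, we have $1<g(s)<ch(s)-0.2245<2.057$, and thus $M(g(s))>M(2.057)>s$. This means that $s<T(s)<g(s)$, so $s_c\ge0.714$ by Proposition \ref{prop:curve}(ii). Hence $a_c<2.057$ and $r(a_c)=e^{1-a_c}>0.347$. Also $p(s_c)\ge M(0.714)>0.950$. As $M(a_c)=s_c$,
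\[
p(a_c)>0.714+\frac{0.347^2\times0.950}{1-0.714\times0.950}>1.069 .
\]
Therefore $k'(s_c)=p(s_c)p(a_c)>1.01$. By \eqref{eq:Fprime}, $F_c$ decreases to the right of $s_c$, and $f(e)<f_1(e)$.

We turn to $z_c$. Let $s=0.35$ and $\varrho=r(T(s))=e^{1-ch(s)+r(s)}$. We have $2.5859<ch(s)<2.586$ and $c_*\le r(s)\le\varrho<1$. So $\varrho>0.256$ and $\varrho e^{-\varrho}<0.2048$, and the latter gives $\varrho<0.268$. It follows that $1.3<T(s)<1.368$, and
\[
g(T(s))>ch(1.368)-0.268>1.370>T(s).
\]
Thus $z_c>T(s)$ and $r(z_c)>0.256$. Since $ch(1.376)-0.256<1.376$, we get $z_c<1.376$. Using $M(0.35)>0.670$,
\[
p(z_c)>M(1.376)+\frac{0.256^2\times0.670}{1-0.35\times0.670}>0.944+0.057>1 .
\]
So $k'(z_c)=p(z_c)^2>1$. By \eqref{eq:Fprime}, $z_c$ is a strict local maximum of $F_c$, and $f(e)<f_0(e)$. This proves (ii).

\medskip\noindent\textbf{The case of $c$ close to $4$.}
Take first $c=4$, for which $c_*>0.079$. For $s\le\min(0.4,s_c)$, the number $\varrho=r(T(s))$ satisfies $\varrho e^{-\varrho}\le4e^{-4h(0.4)}<0.094$. Hence $\varrho<0.105$, then $g(s)>3.648$, and $s\le M(g(s))<0.39$. Thus $s_c<0.4$, $a_c>3.648$ and $r(a_c)<0.105$. By convexity $r'(s_c)<0.01$, so $p(s_c)<1.083$, and \eqref{eq:r} gives $r'(a_c)<0.022$. On $I_c$ we therefore have
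\[
4h-0.105<g<4h-0.079,\qquad M\le p<M+0.022 .
\]
In particular $1.3<z_c<1.8$. These bounds give the following.
\begin{itemize}
\item On $[s_c,0.93]$, we have $g>2.94$, so $k'<(4/e+0.022)(M(2.94)+0.022)<0.97$.
\item We have $g(1.1)>2.691$, so $k(1.1)<4h(2.691)-0.079<0.93$.
\item On $[1.1,1.3]$, we have $1<g<2.718$, so $k'>M(1.3)M(2.718)>1.01$.
\item On $[1.3,z_c]$, we have $1<g<2.43$, so $k'>M(1.8)M(2.43)>1.01$.
\end{itemize}
Hence $k(x)<x$ on $(s_c,z_c)$, with $k'(s_c)<1<k'(z_c)$. These conditions persist for $c$ near $4$. As $g$ exchanges the two sides of $z_c$, the only fixed points of $k$ in $I_c$ are then $s_c$, $z_c$ and $a_c$. Since $F_c$ increases on $[s_c,z_c]$, we obtain $f(c)=f_1(c)$.

\medskip\noindent\textbf{The case of large $c$.}
Now $c_*\sim ce^{-c}$. By \eqref{eq:r}, the function $r$ solves
\[
r(a)=c_*\exp\bigl(c(1-h(s))+r(s)-c_*\bigr),\qquad s=a\,r(a).
\]
Consider the holomorphic functions on the disc $|a|<2c$ with $r(0)=c_*$ and $|r-c_*|\le c_*$. For such a function $|s|\le4cc_*$, so $c\,|1-h(s)|=O(c^3c_*^2)$, and $|r(s)-c_*|\le2c_*^2$ by Schwarz's lemma. The right side of the equation is thus $c_*+O(c^3c_*^3)$. It is also $O(c_*)$-Lipschitz in $r$ for the supremum norm. So the equation has a solution in this class. The graph of $ch-r$ is then made of backward orbits of $\Theta$ converging to the saddle, and this solution is our function $r$.

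Since $r'(0)=0$, Cauchy's estimates give $r'(a)/a=O(cc_*^3)$ for $|a|\le3c/2$. Therefore $r'/M=O(c^3e^{-2c})$ for $|a|\le c+1$. The same bound holds for its first two derivatives on $[0,c]$. On $I_c\subset(0,c]$, we get
\[
Sg(a)\le(\log p)''(a)=-\frac1{a^2}+O(c^3e^{-2c})<0 .
\]
By \eqref{eq:schwarz}, this completes the proof of (iii). \qed

\subsection{Proof of Theorem \ref{th:transitions}}

Convergence and continuity are given by Theorem \ref{th:formula}. By Theorem \ref{th:regimes}, $f$ is analytic on $(1,c']$ and on $[c'',\infty)$ for some $1<c'<c''$. By Proposition \ref{prop:curve}(iii), its restriction to $[c',c'']$ is the minimum of an analytic function over a compact interval with analytic endpoints. It is therefore definable in the real field with restricted analytic functions. A function of one variable definable in this structure is analytic outside a finite set \cite{DM}. Hence $\Sigma$ is finite.

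Suppose that $f$ is analytic on $(1,e)$. It agrees near $1$ with $f_0$, which is analytic on $(1,\infty)$. So $f=f_0$ on $(1,e)$, and $f(e)=f_0(e)$ by continuity. This contradicts Theorem \ref{th:regimes}(ii).

Likewise, $f$ agrees with $f_1$ near $4$. If it were analytic on $(e,4)$, we would get $f(e)=f_1(e)$, which is false as well. \qed

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, The longest path in a random graph, \emph{Combinatorica} 1 (1981), 1--12.

\bibitem{Al} D. Aldous, The $\zeta(2)$ limit in the random assignment problem, \emph{Random Structures Algorithms} 18 (2001), 381--418.

\bibitem{AL} D. Aldous and R. Lyons, Processes on unimodular random networks, \emph{Electron. J. Probab.} 12 (2007), 1454--1508.

\bibitem{AS} D. Aldous and J. M. Steele, The objective method: probabilistic combinatorial optimization and local weak convergence, in \emph{Probability on Discrete Structures}, Springer, 2004, 1--72.

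\bibitem{An1} M. Anastos, A note on long cycles in sparse random graphs, \emph{Electron. J. Combin.} 30(2) (2023), P2.21.

\bibitem{An2} M. Anastos, An improved lower bound on the length of the longest cycle in random graphs, arXiv:2208.06851.

\bibitem{AEKP} M. Anastos, J. Erde, M. Kang and V. Pfenninger, The law of the circumference of sparse binomial random graphs, arXiv:2503.14336.

\bibitem{AF} M. Anastos and A. Frieze, A scaling limit for the length of the longest cycle in a sparse random graph, \emph{J. Combin. Theory Ser. B} 148 (2021), 184--208.

\bibitem{BLS} C. Bordenave, M. Lelarge and J. Salez, Matchings on infinite graphs, \emph{Probab. Theory Related Fields} 157 (2013), 183--208.

\bibitem{CFL} X. Cabr\'e, E. Fontich and R. de la Llave, The parameterization method for invariant manifolds II: regularity with respect to parameters, \emph{Indiana Univ. Math. J.} 52 (2003), 329--360.

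\bibitem{DM} L. van den Dries and C. Miller, On the real exponential field with restricted analytic functions, \emph{Israel J. Math.} 85 (1994), 19--56.

\bibitem{EFM} N. Enriquez, G. Faraud and L. M\'enard, Limiting shape of the Depth First Search tree in an Erd\H{o}s-R\'enyi graph, arXiv:1704.00696.

\bibitem{KaS} R. Karp and M. Sipser, Maximum matchings in sparse random graphs, \emph{22nd Annual Symposium on Foundations of Computer Science} (1981), 364--375.

\bibitem{KW} G. Kemkes and N. Wormald, An improved upper bound on the length of the longest cycle of a supercritical random graph, arXiv:0907.3511.

\bibitem{KrS} M. Krivelevich and B. Sudakov, The phase transition in random graphs: a simple proof, \emph{Random Structures Algorithms} 43 (2013), 131--138.

\bibitem{MMS} E. Marinari, R. Monasson and G. Semerjian, An algorithm for counting circuits: application to real-world and random graphs, arXiv:cond-mat/0507525.

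\bibitem{MS} E. Marinari and G. Semerjian, On the number of circuits in random graphs, arXiv:cond-mat/0603657.

\bibitem{PM} J. Palis and W. de Melo, \emph{Geometric Theory of Dynamical Systems}, Springer, 1982.

\bibitem{Sa} J. Salez, The cavity method for counting spanning subgraphs subject to local constraints, arXiv:1103.3281.

\bibitem{Si} D. Singer, Stable orbits and bifurcation of maps of the interval, \emph{SIAM J. Appl. Math.} 35 (1978), 260--267.

\bibitem{W} J. W\"astlund, Replica symmetry of the minimum matching, \emph{Ann. of Math.} 175 (2012), 1061--1091.

\bibitem{X} \emph{On Erd\H{o}s's conjecture on longest cycles in random graphs}, preprint, arXiv:2612.40658.

\end{thebibliography}

\end{document}
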